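\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\shL}{\mathscr{L}}
\newcommand{\shR}{\mathscr{R}}
\newcommand{\maxid}{\mathfrak{m}}
\newcommand{\primid}{\mathfrak{p}}
\newcommand{\primq}{\mathfrak{q}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
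\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\IC}{\mathit{IC}}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title{Isotropic subspaces and Albanese maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a smooth proper algebraic space, in any characteristic, each minimal relation
$u_1\cup\ldots\cup u_m=0$ between $\ell$-adic classes of degree one comes from a quotient of the Albanese variety in which the
space has a proper image of dimension less than $m$. Thus the generalized Castelnuovo--de Franchis Theorem of Ran and
Catanese holds without Hodge theory, for all $m$.
Moreover, the cohomology ring determines the higher irrational pencils, so their number and dimensions are constant in smooth projective families,
also in mixed characteristic. The proof compares the Mellin transform of the space, which is governed by weights,
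with the Mellin transform of its generic point, which is governed by vanishing theorems.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The Albanese map $X\ra\Alb_X$ turns cohomology classes of degree one into geometry.
The classical instance is the theorem of Castelnuovo and de Franchis: two independent holomorphic one-forms on a complex surface
whose wedge product vanishes come from a curve of genus at least two.
Ran (\cite{Ran}, Proposition II.1) and Catanese (\cite{Catanese}, Theorem 1.14) extended this to any number of forms.
A minimal relation $\omega_1\wedge\ldots\wedge\omega_m=0$ comes from a \emph{higher irrational pencil},
which amounts to a morphism onto a subvariety $Y\subsetneq B$ of dimension $m-1$ that generates an abelian variety $B$.
Catanese deduced that the existence of such pencils can be read off from the cohomology ring (\cite{Catanese}, Theorem 2.25).

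The objects in these statements make sense in every characteristic, once forms are replaced by $\ell$-adic classes.
Indeed, Laurent and Schr\"oer \cite{LS} constructed Albanese maps to para-abelian varieties for all proper algebraic spaces with $h^0(\mathscr{O}_X)=1$.
The proofs, however, consist in integrating the foliation defined by the forms. In characteristic $p>0$ an $\ell$-adic class defines no foliation,
and the quotient by a foliation is merely a purely inseparable morphism.
Arapura pointed out this obstacle for pencils over curves (\cite{Arapura}, Section 4); for $\ell$-adic statements in
characteristic zero see \cite{vDdB}, Section 1.

The purpose of this paper is to establish the theorem of Ran and Catanese, for products of arbitrary length, in all characteristics.
Let $X$ be a smooth proper connected algebraic space over an algebraically closed field $k$, and $\ell$ be a prime that is invertible in $k$.
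Call a subspace of $H^1(X,\bar\QQ_\ell)$ \emph{isotropic} if the cup product over a basis vanishes. Our main result is:

\begin{maintheorem}
{\rm (see Thm.\ \ref{main})}
Let $U\subset H^1(X,\bar\QQ_\ell)$ be a minimal isotropic subspace, and $B$ be the smallest quotient of the Albanese variety
with $U\subset H^1(B,\bar\QQ_\ell)$. Then the image $Y\subset B$ of $X$ satisfies
$$
\dim(Y)<\dim(U)\quad\text{and}\quad Y\neq B.
$$
\end{maintheorem}

The subspace $U$ is not assumed to be stable under any Galois or Frobenius action.
There are versions for singular spaces and for non-closed ground fields. We also obtain the inequality $b_m\geq m(b_1-m)+1$
for spaces without pencils of dimension less than $m$. The second result says that the pencils of all dimensions are cohomological invariants.
It concerns \emph{complete pencils}, which are the quotients $B\neq 0$ where $Y$ has finite stabilizer and $B$ cannot be enlarged without increasing $\dim(Y)$.

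\begin{maintheorem}
{\rm (see Thm.\ \ref{ring})}
Let $X$ and $X'$ be smooth projective varieties over algebraically closed fields, possibly of different characteristics.
Every isomorphism between their graded $\bar\QQ_\ell$-cohomology algebras induces a bijection between their
finitely many complete pencils, which preserves $\dim(Y)$ and $\dim(B)$.
\end{maintheorem}

The heart of the paper is a \emph{non-vanishing theorem} (Theorem \ref{nonvanishing}): if
$$
\dim (U\cap H^1(B,\bar\QQ_\ell))\leq \dim(Y)
$$
holds for all quotients $B$, then $U$ is not isotropic. The condition has the shape of Hall's marriage condition,
and for holomorphic forms the assertion is a form of Ax's theorem on analytic subgroups \cite{Ax}.
In that setting the product is a differential form, which can be tested at the generic point.
In positive characteristic this is impossible, as we shall see for supersingular abelian surfaces.

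Our main observation is that the cup product has a refinement which does survive at the generic point.
It lives in cohomology with coefficients in the universal local system for $U$, that is, in the \emph{Mellin transform} of Gabber and Loeser \cite{GL}.
On the proper space $X$ the Mellin transform is a linear complex, by the weight argument of Bhatt, Schnell and Scholze \cite{BSS},
so the refined class vanishes whenever the cup product does. But this complex need not be acyclic in low degrees, because of special fibers
of the maps $X\ra Y$. At the generic point linearity is lost, while the special fibers disappear. There we
deduce acyclicity from Weissauer's Vanishing Theorem \cite{Weissauer}. The Tate conjecture for endomorphisms of abelian varieties
carries the argument from finite fields to arbitrary ground fields.

The use of linear complexes to study cup products goes back to Green and Lazarsfeld \cite{GreenL}, and to Lazarsfeld and Popa \cite{LP}.
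In positive characteristic, Esnault and Kerz \cite{EK} showed that cohomology jump loci are unions of torsion translates of formal subgroups.
Let us also state what our method does not give. We do not know whether the first theorem remains true if the product is only
numerically trivial, or whether the smallest dimension of an isotropic subspace is independent of $\ell$.

\medskip
The paper is organized as follows: Section \ref{Quotients} contains preliminaries on quotients of abelian varieties and their specializations.
In Section \ref{Mellin} we recall the Mellin transform, and in Section \ref{Generic} we prove the vanishing result at the generic point.
This is applied in Section \ref{Cup} to obtain the non-vanishing theorem.
Section \ref{Isotropic} contains the main result and its consequences.
In the final Section \ref{Pencils} we recover the pencils from the cohomology ring.

\section{Quotients of abelian varieties}
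\label{Quotients}

Throughout, $k$ is an algebraically closed field, $\ell$ is a prime invertible in $k$, and $\Lambda=\bar\QQ_\ell$.
We write $H^i(X)=H^i(X,\Lambda)$ and ignore Tate twists. Varieties are integral.

Let $A$ be an abelian variety and $V=H^1(A)$, so that $H^*(A)=\bigwedge V$.
By a \emph{quotient} of $A$ we mean $B=A/A'$ for an abelian subvariety $A'\subset A$. It defines the subspace
$$
V_B=H^1(B)=\operatorname{Ker}(V\lra H^1(A')).
$$
These subspaces are stable under intersections. There are only countably many, because each $A'$ is the image of an endomorphism.
By Chow's Theorem, no new abelian subvarieties appear under extensions of a separably closed ground field (\cite{Conrad}, Corollary 3.21).

Given a morphism $f:X\ra A$ from an irreducible algebraic space of finite type, we write $d_B$ for the dimension of the closure of its image in $B$.
Classes on $A$ and their pull-backs to $X$ are denoted by the same letter.

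\begin{lemma}
\label{cup length}
Suppose $X$ is a smooth projective variety. Then $\bigwedge^iV_B\ra H^i(X)$ is non-zero if and only if $0\leq i\leq 2d_B$.
If $d_B=\dim(B)$, the map $H^*(B)\ra H^*(X)$ is injective.
\end{lemma}

\proof
The map factors over the cohomology of the image of $X$, which vanishes in degrees $i>2d_B$.
On the other hand, the $d_B$-th power of an ample class on $B$ remains non-zero on $X$. So some product of $2d_B$ elements of $V_B$ is non-zero,
and so are its partial products. For the last assertion, note that every non-zero ideal in an exterior algebra contains the top degree.
\qed

\medskip
Fix a quotient $B=A/A'$, let $Y\subset B$ be the closure of the image of $X$, and $\Omega$ be an algebraic closure of $k(Y)$.
Let $F$ be an irreducible component of the geometric generic fiber $X\times_Y\Spec(\Omega)$, with reduced structure.
After a translation, which acts trivially on cohomology, we get a morphism $F\ra A'_\Omega$. In particular, the restriction $V\ra H^1(F)$ factors over $V/V_B=H^1(A')$.

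\begin{lemma}
\label{fibers}
Suppose $X$ is a variety. For each abelian subvariety $A''\subset A'$, the image of $F$ in $(A'/A'')_\Omega$ has dimension $d_{A/A''}-d_B$.
\end{lemma}

\proof
Let $Y'$ be the closure of the image of $X$ in $A/A''$. The generic point of $F$ lies over the generic point of $X$.
So the function field of the image of $F$ is a compositum of $\Omega$ and $k(Y')$ over $k(Y)$.
\qed

\medskip
We shall frequently pass to finite fields. Any finite collection of varieties and morphisms extends over a normal integral affine scheme $S$
of finite type over $\ZZ[1/\ell]$, whose function field $k_0$ lies in $k$. We may assume that $A$ extends to a family of abelian varieties.
The Galois group $G$ of $k_0$ acts on $V$.
Choose a geometric point $s$ over a closed point of $S$, and a specialization from the geometric generic point to $s$. This identifies $V$ with $H^1(A_s)$.
Usually $A_s$ has more quotients than $A$. This is remedied by the following observation:

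\begin{lemma}
\label{tate}
For each quotient $D$ of $A_s$, there is a quotient $B$ of $A$ such that $V_B\subset V_D$, and such that $V_B$ contains every subspace $W\subset V_D$
that is stable under a subgroup of finite index in $G$.
\end{lemma}

\proof
Write $D=A_s/N$ and $E=\End(A)\otimes\QQ$. Let $I\subset E$ be the kernel of the map $E\ra\Hom(N,A_s)\otimes\QQ$ given by specialization and restriction.
Since
$$
\Hom(N,A_s)\otimes\Lambda\lra \Hom(V,H^1(N))
$$
is injective, an element $e\in E\otimes\Lambda$ satisfies $e^*V\subset V_D$ if and only if $e\in I\otimes\Lambda$.
Choose endomorphisms $e_1,\ldots,e_r$ spanning $I$, let $A'$ be the reduced identity component of their common kernel, and put $B=A/A'$.
Then $V_B=\sum e_i^*V\subset V_D$.

The stabilizer of $W$ in $G$ is closed and of finite index, hence open. After shrinking it to a smaller open subgroup,
the representation $V$ is semisimple and its commutant is the image of $E\otimes\Lambda$. This is the theorem of Tate, Zarhin, Mori and Faltings
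(\cite{Tate}; \cite{MB}, Chapter XII; \cite{FW}, Chapter VI).
So $W=e^*V$ for some $e\in E\otimes\Lambda$. Then $e\in I\otimes\Lambda$, and thus $W\subset V_B$.
\qed

\section{The Mellin transform}
\label{Mellin}

Let $\Gamma=T_\ell(A)$ be the Tate module, so that $V^\vee=\Gamma\otimes\Lambda$.
The ring $\shR=\ZZ_\ell[[\Gamma]]\otimes\Lambda$ is regular, noetherian and Jacobson, and its maximal ideals correspond to the continuous characters
$\chi:\Gamma\ra\Lambda^\times$ (\cite{GL}, Proposition A.2.2.3). Write $L_\chi$ for the resulting local systems.
The tower of multiplications by $\ell^n$ defines a lisse sheaf $\shL$ on $A$, of rank one over $\ZZ_\ell[[\Gamma]]$.

Let $Z\ra A$ be a morphism from a variety, and $K\in D^b_c(Z,\Lambda)$. Then $R\Gamma(Z,K\otimes\shL)$ is a perfect complex over $\shR$.
Its formation commutes with passing to quotients of the coefficient ring, and its fiber at $\chi$ is $R\Gamma(Z,K\otimes L_\chi)$;
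see \cite{EK}, Proposition 4.1. Here and in what follows, tensor products with complexes are derived.

For each subspace $U\subset V$, write $R_U$ for the completed symmetric algebra of $U^\vee$. This is a regular local ring of dimension $\dim(U)$,
and a quotient of $R=R_V$. Sending the group element $\gamma\in\Gamma$ to $\exp(\gamma)$ identifies $R$ with the completion of $\shR$ at the trivial character.
We call
$$
C(Z,K)=R\Gamma(Z,K\otimes\shL)\otimes_{\shR}R
$$
the \emph{Mellin transform}, and put $C(Z)=C(Z,\Lambda)$. It is contravariant in $Z$, and its closed fiber is $R\Gamma(Z,\Lambda)$.
For each quotient $B$, the complex $C(Z)\otimes_RR_{V_B}$ is the Mellin transform for the composition $Z\ra B$.
For an abelian subvariety $A'\subset A$, we regard $T_\ell(A')\subset V^\vee$ as a set of linear forms in $R$.

Our work relies on the following two results from the Introduction of \cite{Weissauer}. The exceptional set in (i) is the one meant by the phrase ``most characters'',
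as defined in \cite{KW}; see also \cite{FFK}, Chapter 2.

\begin{theorem}[Weissauer]
\label{weissauer}
Let $K$ be a perverse sheaf on $A$.
\begin{enumerate}
\item[(i)] Suppose $k=\bar\FF_p$, and that $K$ is defined over a finite field. Then there are finitely many non-zero abelian subvarieties $A_i\subset A$
and characters $\chi_i$ of $T_\ell(A_i)$ such that $H^j(A,K\otimes L_\chi)=0$ for $j\neq 0$, provided that $\chi|T_\ell(A_i)\neq\chi_i$ for all $i$.
\item[(ii)] Suppose $K$ is simple, defined over a finitely generated field, and has Euler characteristic zero. Then $K$ is invariant under translations
by some non-zero abelian subvariety.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{formal vanishing}
In situation {\rm (i)}, let $\primid\subset R$ be a prime ideal containing none of the $T_\ell(A_i)$. Then
$H^j(C(A,K)\otimes\kappa(\primid))=0$ for $j\neq 0$.
\end{corollary}

\proof
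The primes of $\shR$ at which the fiber of $R\Gamma(A,K\otimes\shL)$ has cohomology in a degree $j\neq 0$ form a closed set.
Since $\shR$ is Jacobson, it lies in the union of the closed sets defined by $\chi|T_\ell(A_i)=\chi_i$.
The preimage of the $i$-th set in $\Spec(R)$ is empty if $\chi_i\neq 1$, and is the zero locus of $T_\ell(A_i)$ otherwise.
\qed

\begin{lemma}
\label{specialization}
Extend $Z\ra A$ over a scheme $S$ as in Section \ref{Quotients}. After shrinking $S$, specialization gives an isomorphism
$C(Z)\simeq C(Z_s)$ in the derived category of $R$.
\end{lemma}

\proof
Write $h:Z_S\ra S$ for the structure morphism. By generic base-change (\cite{SGA45}, Th.\ finitude, Theorem 1.9), we may assume that the $R^ih_*\FF_\ell$
are lisse and commute with base-change. Let $\tilde S$ be the strict henselization at $s$. Then the restriction maps
$$
R\Gamma(Z_s,M)\longleftarrow R\Gamma(Z_{\tilde S},M)\lra R\Gamma(Z,M)
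$$
are isomorphisms for $M=\FF_\ell$. The sheaf $\shL$ extends to $A_{\tilde S}$. Its reductions modulo powers of the maximal ideal of $\ZZ_\ell[[\Gamma]]$
are successive extensions of the constant sheaf $\FF_\ell$, so the maps are isomorphisms for these as well. Now pass to the limit.
\qed

\medskip
Let $H$ be a graded module over $\bigwedge V$. Choose dual bases $v_i\in V$ and $x_i\in V^\vee$. The \emph{linear complex} of $H$
is $H\otimes_\Lambda R$ with differential $\sum v_i\otimes x_i$.
The next result is a variant of \cite{BSS}, Theorem 1.4, and rests on the same weight argument. We include a proof.

\begin{proposition}
\label{linearity}
{\rm (i)} Suppose $k=\bar\FF_p$, and that $K\in D^b_c(A,\Lambda)$ comes from a pure complex over a finite field.
Then $C(A,K)$ is represented by the linear complex of $H^*(A,K)$.

{\rm (ii)} For any $k$, and any morphism $f:X\ra A$ from a smooth projective variety, $C(X)$ is represented by the linear complex of $H^*(X)$.
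\end{proposition}

\proof
For (i), let $w$ be the weight of $K$, so that $H^i=H^i(A,K)$ is pure of weight $w+i$ by \cite{Deligne}.
Represent $C(A,K)$ by a minimal complex $F^\bullet$ of finite free $R$-modules. Then $F^i/\maxid F^i=H^i$, where $\maxid\subset R$ is the maximal ideal.
The geometric Frobenius acts on $R$ through its linear action on $V^\vee$, which has weight $-1$. It acts semilinearly on $C(A,K)$, and we lift this to a
semilinear chain map $\varphi$ of $F^\bullet$.

On $\maxid^rF^i/\maxid^{r+1}F^i$, the eigenvalues of $\varphi$ have weight $w+i-r$. In each of the finite-dimensional spaces $F^i/\maxid^nF^i$, take the sum
of the generalized eigenspaces of weight $w+i$, and let $E^i\subset F^i$ be their inverse limit. It is stable under $\varphi$ and maps bijectively onto $H^i$. Hence
$$
F^i=E^i\otimes R=\prod_{r\geq 0}E^i\otimes\Sym^r(V^\vee),
$$
where the $r$-th factor has weight $w+i-r$. The differential commutes with $\varphi$, so it maps $E^i$ into $E^{i+1}\otimes V^\vee$.

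It remains to identify the map $H^i\ra H^{i+1}$ obtained by contracting with some $v\in V$. Base-change along $R\ra\Lambda[\epsilon]$, $x\mapsto x(v)\epsilon$
shows that it is the coboundary for the extension of $\Lambda$ by $\Lambda$ with class $v$, tensored with $K$. This is multiplication by $v$, up to a
sign depending only on $i$, which can be absorbed in the identification $E^i=H^i$.

Assertion (ii) follows from (i) applied to $Rf_{s*}\Lambda$, by Lemma \ref{specialization}.
\qed

\section{Vanishing at the generic point}
\label{Generic}

Let us call a prime ideal $\primid\subset R$ \emph{general} if it contains $T_\ell(A')$ for no abelian subvariety $A'\neq 0$.
Given $f:X\ra A$, one would like the fibers of $C(X)$ at general primes to vanish in degrees $j<d_A$.
This is false, for example when $X$ is the blowing-up of a point in an abelian threefold. It becomes true after shrinking $X$:

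\begin{proposition}
\label{generic vanishing}
Let $f:X\ra A$ be a morphism from a variety. Every dense open set $Z_1\subset X$ contains a dense open set $Z$ such that
$$
H^j(C(Z)\otimes\kappa(\primid))=0
$$
for all $j<d_A$ and all general primes $\primid\subset R$.
\end{proposition}

\proof
Put $d=d_A$. Choose a smooth dense open set $Y^\circ$ in the closure of $f(X)$, so small that the morphism
$$
g:Z=Z_1\cap f^{-1}(Y^\circ)\lra Y^\circ
$$
has lisse direct images $R^ig_*\FF_\ell$. Extend the situation over a scheme $S$ as in Section \ref{Quotients}.
After shrinking $S$, Lemma \ref{specialization} applies, the scheme $Y^\circ_S$ is smooth of relative dimension $d$,
and the direct images of $\FF_\ell$ under $g_S$ are lisse and commute with base-change in $S$.

By d\'evissage, the sheaves $R^ig_{s*}\Lambda$ are lisse on $Y^\circ_s$. They vanish for $i<0$, so $Rg_{s*}\Lambda$ sits in perverse degrees $\geq d$.
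Direct image under the embedding $Y_s^\circ\ra A_s$ is left exact for the perverse $t$-structure.
So the direct image $K$ of $\Lambda$ under $Z_s\ra A_s$ also sits in perverse degrees $\geq d$. It is defined over a finite field,
and $C(A_s,K)=C(Z_s)\simeq C(Z)$ by the projection formula.

Let $N\subset\Spec(R)$ be the closed set of primes with $H^j(C(Z)\otimes\kappa(\primid))\neq 0$ for some $j<d$.
We have to show that it contains no general prime. It suffices to check this for the generic point $\primq$ of an irreducible component of $N$.
Let $W\subset V$ be the annihilator of the space of linear forms $\primq\cap V^\vee$.
Corollary \ref{formal vanishing}, applied to the perverse cohomology sheaves of $K$, shows that $\primq$ contains the Tate module of some non-zero abelian subvariety of $A_s$.
In other words, $W\subset V_D\neq V$ for some quotient $D$ of $A_s$.

The Galois group $G$ acts on $R$ through its action on $V^\vee$, and semilinearly on $C(Z)$. So it preserves $N$, and a subgroup of finite index
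stabilizes $\primq$ and $W$. By Lemma \ref{tate}, there is a quotient $B=A/A'$ with $W\subset V_B\subset V_D$.
Then $A'\neq 0$ and $T_\ell(A')\subset\primq$.
\qed

\section{Non-vanishing of cup products}
\label{Cup}

We now come to the central result:

\begin{theorem}
\label{nonvanishing}
Let $f:X\ra A$ be a morphism from a smooth projective variety, and $U\subset V$ be a subspace with basis $u_1,\ldots,u_m$. Suppose that
\begin{equation}
\label{hall}
\dim(U\cap V_B)\leq d_B
\end{equation}
for every quotient $B$ of $A$. Then $u_1\cup\ldots\cup u_m$ is non-zero in $H^m(X)$.
\end{theorem}

\proof
For each $R_U$-module $M$, we define
$$
T^j(M)=\varinjlim_Z H^j(C(Z)\otimes_RM),
$$
where $Z$ runs over the dense open sets of $X$. These functors form a cohomological $\delta$-functor, and commute with filtered direct limits and direct sums.
They vanish for $j<0$, because a minimal free complex representing $C(Z)$ sits in degrees $\geq 0$. We proceed in four steps.

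\medskip
{\bf Step 1:} \emph{For each prime $\primid\subset R_U$ and $j<m-\hgt(\primid)$, we have $T^j(\kappa(\primid))=0$.}
Let $\tilde\primid\subset R$ be the preimage, $A'\subset A$ be the largest abelian subvariety with $T_\ell(A')\subset\tilde\primid$, and $B=A/A'$.
The ring $R_{V_B}$ is the quotient of $R$ by the ideal generated by $T_\ell(A')$. So $\tilde\primid$ defines a prime in $R_{V_B}$ with residue field $\kappa(\primid)$.
It is general with respect to $B$, by the maximality of $A'$. Proposition \ref{generic vanishing} for the morphism $X\ra B$ gives
$T^j(\kappa(\primid))=0$ for $j<d_B$. On the other hand, $R_U/\primid$ is a quotient of $R_U\otimes_RR_{V_B}=R_{U\cap V_B}$. Using \eqref{hall}, we get
$$
m-\hgt(\primid)=\dim(R_U/\primid)\leq\dim(U\cap V_B)\leq d_B.
$$

\medskip
{\bf Step 2:} \emph{We have $T^j(R_U)=0$ for $j<m$.}
The ring $R_U$ is regular. So in its minimal injective resolution, the term $I^c$ is the sum of the injective hulls of the $R_U/\primid$ with $\hgt(\primid)=c$.
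Such a hull is a filtered union of successive extensions of $\kappa(\primid)$. By step 1, we have $T^j(I^c)=0$ for $j<m-c$.
Split the resolution into short exact sequences $0\ra N_c\ra I^c\ra N_{c+1}\ra 0$, with $N_0=R_U$. The exact sequences
$$
T^{j-1}(N_{c+1})\lra T^j(N_c)\lra T^j(I^c)
$$
give $T^j(N_c)=0$ for $j<m-c$, by descending induction starting with the trivial case $c=m$.

\medskip
{\bf Step 3:} \emph{We construct a non-zero class in $H^m(C(X)\otimes_RR_U)$.}
Split the Koszul resolution of the residue field of $R_U$ into short exact sequences
$$
0\lra M_{i+1}\lra P_i\lra M_i\lra 0,\qquad 0\leq i<m,
$$
where $P_i$ is free, $M_0=\Lambda$ and $M_m=R_U$. For every perfect complex $C$ over $R_U$, the composition of the coboundaries is a map
$$
\partial:H^0(C\otimes\Lambda)\lra H^m(C),
$$
which is natural in $C$. By step 2, all coboundaries $T^i(M_i)\ra T^{i+1}(M_{i+1})$ with $i<m$ are injective, hence so is their composition $T^0(\Lambda)\ra T^m(R_U)$.
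The unit $1\in H^0(X)$ has non-zero image in $T^0(\Lambda)=\varinjlim H^0(Z)$. Consequently $\partial(1)\in H^m(C(X)\otimes_RR_U)$ is non-zero.

\medskip
{\bf Step 4:} \emph{We compute this class.}
By Proposition \ref{linearity}, the complex $C(X)\otimes_RR_U$ is represented by $H^*(X)\otimes R_U$ with differential $\sum u_i\otimes y_i$,
where $y_i\in U^\vee$ is the dual basis. Endow $L=\bigwedge U\otimes R_U$ with the differential given by the same formula. Then cup product is a homomorphism of complexes
$$
L\lra H^*(X)\otimes R_U
$$
that sends $1$ to $1$. Now $L$ is the Koszul complex for $y_1,\ldots,y_m$, so $H^m(L)$ is spanned over $\Lambda$ by the class of $(u_1\wedge\ldots\wedge u_m)\otimes 1$.
By naturality, $\partial(1)$ is a multiple of the class of $(u_1\cup\ldots\cup u_m)\otimes 1$. In light of step 3, the cup product is non-zero.
\qed

\medskip
Note that the cup product itself may vanish at the generic point. Let $E$ be a supersingular elliptic curve and $X=A=E\times E$.
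Choose non-zero classes $u_1,u_2$ coming from the two factors. Their span satisfies \eqref{hall}, because different one-dimensional quotients give transversal planes $V_B$.
However, $H^2(X)$ is spanned by divisor classes, so $u_1\cup u_2$ vanishes on a dense open set. The class $\partial(1)$ does not.

\section{Isotropic subspaces}
\label{Isotropic}

The failure of \eqref{hall} does not yet produce a pencil, because $X\ra B$ might be surjective.
To go further we apply Theorem \ref{nonvanishing} to generic fibers, together with a version of the Leray--Hirsch Theorem.
For a variety $Y$, normalize the intersection complex $\IC_Y$ so that it equals $\Lambda$ on the smooth locus, and put $\IH^*(Y)=H^*(Y,\IC_Y)$.
Linearity of homogeneous maps is understood up to the usual signs.

\begin{proposition}
\label{leray hirsch}
Let $g:X\ra Y$ be a surjection of projective varieties, with $X$ smooth. There is an $H^*(Y)$-linear map $\iota:\IH^*(Y)\ra H^*(X)$ with $\iota(1)=1$
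and the following property: if $\beta\in H^b(X)$ is non-zero on the geometric generic fiber, then $a\mapsto\iota(a)\cup\beta$ has an $H^*(Y)$-linear retraction.
In particular, $g^*(\alpha)\cup\beta\neq 0$ for each $\alpha\in H^*(Y)$ with $g^*(\alpha)\neq 0$.
\end{proposition}

\proof
By the Decomposition Theorem (\cite{BBD}, Sections 5.4 and 6.2), the complex $K=Rg_*\Lambda$ is a sum of shifted simple perverse sheaves.
The class $\beta$ is a morphism $\Lambda\ra K[b]$ that is non-zero on the generic stalk. The same then holds for its component in one of the summands.
On a dense open set, this summand is an irreducible local system in degree zero having a non-zero section. So the summand is $\IC_Y$, and we obtain
a projection $r:K[b]\ra\IC_Y$ such that $r\circ\beta$ is generically the identity.

For $\beta=1$, let $\iota:\IC_Y\ra K$ be the inclusion of this summand. Its composition with $\Lambda\ra\IC_Y$ is a non-zero element of $H^0(X)=\Lambda$,
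and after rescaling it equals $1$. For arbitrary $\beta$, the composition
$$
\IC_Y\stackrel{\iota}{\lra}K\stackrel{\cup\beta}{\lra}K[b]\stackrel{r}{\lra}\IC_Y
$$
is generically the identity. It is thus the identity, because $\IC_Y$ is simple up to shift. Passing to cohomology gives the retraction.
The last assertion follows from $g^*(\alpha)=\iota(\alpha\cdot 1)$.
\qed

\medskip
Now let $X$ be a smooth proper connected algebraic space, and $f:X\ra A$ be its Albanese map (\cite{LS}, Corollary 10.5),
where we choose an origin on the para-abelian variety. The group scheme $\Pic^\tau_{X/k}$ is proper, and $f^*$ identifies $\Pic^\tau_{A/k}$ with its
maximal abelian subvariety (\cite{LS}, Proposition 2.3 and Definition 8.1). So the Kummer sequence gives $V=H^1(X)$.

\begin{definition}
An $m$-dimensional subspace $U\subset V$ is called \emph{isotropic} if the map $\bigwedge^mU\ra H^m(X)$ is zero.
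It is \emph{minimal isotropic} if in addition no proper subspace is isotropic.
\end{definition}

\begin{theorem}
\label{main}
Let $U\subset V$ be a minimal isotropic subspace, and $B$ be the smallest quotient of $A$ with $U\subset V_B$. Then
$d_B<\dim(U)$ and $d_B<\dim(B)$.
\end{theorem}

\proof
We prove this for an arbitrary morphism $f:X\ra A$ to an abelian variety.
By Chow's Lemma and \cite{deJong}, there is a generically finite surjection $X'\ra X$ from a smooth projective variety.
It induces an injection on cohomology, by Poincar\'e duality, and does not change the numbers $d_B$. So we may assume that $X$ is projective. Put $m=\dim(U)$.

Choose a quotient $D=A/A'$ for which the integer
$$
\delta(D)=\dim(U\cap V_D)-d_D
$$
is maximal. We have $\delta(D)>0$ by Theorem \ref{nonvanishing}. Choose a basis $u_1,\ldots,u_r$ of $U\cap V_D$, and extend it to a basis $u_1,\ldots,u_m$ of $U$.
Let $Y\subset D$ be the image of $X$. We claim that $\beta=u_{r+1}\cup\ldots\cup u_m$ is non-zero on the geometric generic fiber of $X\ra Y$.

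To see this, let $F\ra A'_\Omega$ be a component of this fiber as in Lemma \ref{fibers}, and $F'\ra F$ be an alteration with $F'$ smooth and projective.
The classes $u_{r+1},\ldots,u_m$ give a basis for the image $U'$ of $U$ in $V/V_D=H^1(A'_\Omega)$.
Each quotient of $A'_\Omega$ comes from an abelian subvariety $A''\subset A'$. With $D'=A/A''$, the inequality $\delta(D')\leq\delta(D)$ gives
$$
\dim\big(U'\cap H^1(A'/A'')\big)=\dim(U\cap V_{D'})-\dim(U\cap V_D)\leq d_{D'}-d_D.
$$
The right-hand side is the dimension of the image of $F'$ in $(A'/A'')_\Omega$. So Theorem \ref{nonvanishing} applies to $F'$ over the field $\Omega$, and proves the claim.

Suppose $r<m$. Then $u_1\cup\ldots\cup u_r$ is non-zero on $X$, by the minimality of $U$, and comes from $Y$.
By Proposition \ref{leray hirsch} its product with $\beta$ is non-zero, contradiction. Thus $U\subset V_D$, and $\delta(D)>0$ means $d_D<m$.
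Since $B$ is a quotient of $D$, we get $d_B<m$. Finally, $H^*(B)\ra H^*(X)$ annihilates $\bigwedge^mU$, so $d_B<\dim(B)$ by Lemma \ref{cup length}.
\qed

\begin{corollary}
\label{singular}
Let $X$ be any irreducible proper algebraic space, and $f:X\ra A$ be a morphism to an abelian variety. If $U\subset H^1(A)$ is isotropic on $X$,
there is a quotient $B$ with $d_B<\dim(U\cap V_B)$ and $d_B<\dim(B)$.
\end{corollary}

\proof
Replace $X$ by a smooth projective variety that surjects onto it, and $U$ by a subspace that is minimal isotropic on this variety.
The preceding proof applies.
\qed

\medskip
We return to the smooth case. The following is the analogue of Catanese's statement on strict wedge subspaces:

\begin{corollary}
\label{wedge}
Let $W\subset H^1(X)$ be a subspace with $\dim(W)>r\geq 1$. Suppose that all products of $r+1$ classes from $W$ vanish, whereas
any $r$ independent classes from $W$ have non-zero product. Then $W\subset V_B$ for a quotient with $d_B\leq r$ and $d_B<\dim(B)$.
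\end{corollary}

\proof
Each subspace of dimension $r+1$ in $W$ is minimal isotropic, hence lies in such a $V_B$.
This covers the Grassmannian by countably many closed sets. It is irreducible and $\Lambda$ is uncountable, so one of them is everything.
\qed

\begin{corollary}
\label{inequality}
Let $1\leq m\leq b_1(X)$, and suppose that $d_B\geq\min(m,\dim B)$ for all quotients $B$ of the Albanese variety.
Then any $m$ independent classes in $H^1(X)$ have non-zero product, and
$$
b_m(X)\geq m\,(b_1(X)-m)+1.
$$
\end{corollary}

\proof
By the theorem, there is no isotropic subspace of dimension $\leq m$. So the kernel of $\bigwedge^mV\ra H^m(X)$ defines a linear space that is disjoint from the
Grassmannian, which has dimension $m(b_1-m)$.
\qed

\medskip
Since the quotient in Theorem \ref{main} is canonical, the result descends:

\begin{corollary}
\label{descent}
Suppose $k$ is the algebraic closure of a field $k_1$, that $X=X_1\otimes k$, and that the minimal isotropic subspace $U$ is Galois stable.
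Then there is a non-surjective morphism $X_1\ra Q$ to a para-abelian variety over $k_1$, whose image has dimension less than $\dim(U)$,
such that $Q\otimes k$ is a quotient of the Albanese variety and $U\subset H^1(Q\otimes k)$.
\end{corollary}

\proof
The Albanese variety $P$ of $X_1$ commutes with field extensions, and is a torsor under an abelian variety $A_1$ (\cite{LS}, Corollary 10.5 and Theorem 5.3).
The kernel of $A\ra B$ is defined over the separable closure and is Galois stable. So it descends to an abelian subvariety $A_1'\subset A_1$, and we take $Q=P/A'_1$.
\qed

\section{Pencils and the cohomology ring}
\label{Pencils}

In this section $X$ is a smooth projective variety, $f:X\ra A$ is its Albanese map, and $V=H^1(X)$.

\begin{definition}
A quotient $B\neq 0$ of $A$ is called a \emph{pencil} if the image $Y\subset B$ of $X$ has finite stabilizer.
A quotient $B$ is \emph{complete} if $d_{B'}>d_B$ for all quotients with $V_{B'}\supsetneq V_B$.
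\end{definition}

Every pencil has $d_B<\dim(B)$. Conversely, any quotient with $d_B<\dim(B)$, for instance the one in Theorem \ref{main}, yields a complete pencil whose image has dimension at most $d_B$.
For this one divides by the reduced identity component of the stabilizer, and then enlarges the quotient as much as possible without changing the dimension of the image.
The stabilizer remains finite, because the new image is generically finite over the old one.

We first express both conditions in terms of the subspace $V_B$ inside the ring $H^*(X)$. By Lemma \ref{cup length}, it determines $d=d_B$.
It also determines the line spanned by the homology class $[Y]\in\bigwedge^{2d}V_B^\vee$, because the kernel of $\bigwedge^{2d}V_B\ra H^{2d}(X)$ is the hyperplane
annihilated by $[Y]$. Recall that the wedge product in homology is the Pontryagin product.

\begin{lemma}
\label{stabilizer}
A closed subvariety $Y$ in an abelian variety $B\neq 0$ has finite stabilizer if and only if $\lambda\wedge[Y]\neq 0$ for all non-zero $\lambda\in H_1(B)$.
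\end{lemma}

\proof
Suppose $Y$ is invariant under an abelian subvariety $N\neq 0$. Choose a subvariety $Y_1\subset Y$ that is generically finite and surjective over $Y/N$.
Then $[N]\wedge[Y_1]$ is a non-zero multiple of $[Y]$, and it is annihilated by $H_1(N)$.

For the converse we use induction on the codimension of $Y$. A divisor with finite stabilizer is ample (\cite{Mumford}, Section 6, Application 1).
So its class in $\bigwedge^2H^1(B)$ is non-degenerate, and this is the Poincar\'e dual of our assertion.
Now suppose the codimension is at least two, and put $d=\dim(Y)$. Choose an integral curve $C\subset B$ through the origin that generates $B$.
Then $Y+C$ has dimension $d+1$, and $[Y]\wedge[C]$ is a non-zero multiple of $[Y+C]$. It suffices to check that $Y+C$ has finite stabilizer.

Suppose it is invariant under an abelian subvariety $N$ of dimension $n>0$, and write $\pi:B\ra B/N$ for the projection. Then $\pi(Y+C)$ has dimension $d+1-n$.
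The dimension of $\pi(Y)$ is at least $d+1-n$, because $Y$ is not $N$-invariant. Hence $\pi(Y)+\pi(C)=\pi(Y)$. This gives $\pi(Y)=B/N$ and $Y+C=B$, contradiction.
\qed

\begin{lemma}
\label{complete}
For a quotient $B$, the following are equivalent:
\begin{enumerate}
\item[(i)] $B$ is complete.
\item[(ii)] Each $w\in V\smallsetminus V_B$ is non-zero on the geometric generic fiber of $X\ra Y$.
\item[(iii)] For each $w\in V\smallsetminus V_B$, the image of $w\wedge\bigwedge^{2d_B}V_B$ in $H^*(X)$ is non-zero.
\end{enumerate}
\end{lemma}

\proof
Write $B=A/A'$. If (i) holds, Lemma \ref{fibers} shows that the image of $F\ra A'_\Omega$ lies in no translate of a proper abelian subvariety.
Then the alternating sum map $F^{2n}\ra A'_\Omega$ is surjective for large $n$, hence injective on cohomology. By the K\"unneth formula,
$V/V_B\ra H^1(F)$ is injective, which gives (ii). The implication (ii)$\Rightarrow$(iii) follows from Proposition \ref{leray hirsch} and Lemma \ref{cup length}.
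Finally, if $V_{B'}\supsetneq V_B$ and $d_{B'}=d_B$, then any $w\in V_{B'}\smallsetminus V_B$ violates (iii), by Lemma \ref{cup length}.
\qed

\medskip
It remains to recognize the subspaces $V_B$ themselves. For $v\in V$, let $h(v)$ be the total dimension of the cohomology of the complex $(H^*(X),v\cup)$, and consider the closed sets
$$
J_n(X)=\{v\in V\mid h(v)\geq n\}.
$$
Over the complex numbers, the following description goes back to \cite{GreenL}:

\begin{lemma}
\label{jump}
Each $J_n(X)$ is a finite union of subspaces of the form $V_B$.
\end{lemma}

\proof
First suppose $k=\bar\FF_p$. We prove the assertion for the module $H^*(A,K)$ instead of $H^*(X)$, where $A$ is any abelian variety
and $K$ is any pure complex defined over a finite field. We use induction on $\dim(A)$, the case $A=0$ being trivial.

We claim that $h$ is constant outside finitely many proper subspaces $V_{B_i}$. The complex $K$ is the sum of its shifted perverse cohomology sheaves,
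and these are pure (\cite{BBD}, Corollary 5.4.4 and Theorem 5.4.5). So for the claim we may assume that $K$ is perverse. Put $B_i=A/A_i$, with $A_i$ as in Theorem \ref{weissauer}.
Let $v$ be outside the $V_{B_i}$. The kernel of $R\ra\Lambda((t))$, $x\mapsto x(v)t$ contains none of the $T_\ell(A_i)$.
By Corollary \ref{formal vanishing} and Proposition \ref{linearity}, the complex $H^*(A,K)\otimes\Lambda((t))$ with differential $tv$ has cohomology only in degree zero.
So $h(v)$ is the Euler characteristic, and the claim follows.

Consequently the closed set $J_n$ equals $V$, or is contained in $\bigcup V_{B_i}$. On $V_{B_i}$, the function $h$ coincides with the corresponding function for the direct image of $K$ on $B_i$.
This complex is pure, so the induction hypothesis applies.

For general $k$, specialize $X\ra A$ as in Section \ref{Quotients}. This does not change the module $H^*(X)$, so each irreducible component of $J_n(X)$ has the form $V_D$ for a quotient $D$ of $A_s$.
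The Galois group permutes the finitely many components. Lemma \ref{tate} now shows that $V_D=V_B$ for a quotient $B$ of $A$.
\qed

\begin{proposition}
\label{component}
If $B$ is a complete pencil, then $V_B$ is an irreducible component of some $J_n(X)$.
\end{proposition}

\proof
Choose $v\in V_B$ for which $n=h(v)$ is minimal, so that $V_B\subset J_n(X)$.
Since $Y$ has finite stabilizer, the Euler characteristic of $\IH^*(Y)$ is non-zero, by Theorem \ref{weissauer} (ii).
So there is a homogeneous $a\in\IH^*(Y)$ with $va=0$ and $a\notin v\cdot\IH^*(Y)$.

Let $w\in V\smallsetminus V_B$. By Lemma \ref{complete}, we can apply Proposition \ref{leray hirsch} with $\beta=w$. It shows that $z=\iota(a)$ satisfies
$$
vz=0\quad\text{and}\quad wz\notin v\cdot H^*(X).
$$
Choose $e_1,\ldots,e_r\in H^*(X)$ such that the $ve_i$ form a basis of $v\cdot H^*(X)$. The vectors $(v+tw)e_1,\ldots,(v+tw)e_r,wz$ are independent for $t=0$,
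hence for almost all $t\in\Lambda$. For $t\neq 0$ they lie in the image of multiplication by $v+tw$. So for almost all $t$ this map has rank $>r$, and $h(v+tw)<n$.
It follows that $J_n(X)$ contains no linear subspace strictly larger than $V_B$. By Lemma \ref{jump}, the subspace $V_B$ is a component.
\qed

\begin{theorem}
\label{ring}
Let $X$ and $X'$ be smooth projective varieties over algebraically closed fields in which $\ell$ is invertible, and $\psi:H^*(X)\ra H^*(X')$ be an isomorphism of graded $\Lambda$-algebras.
Then both have only finitely many complete pencils, and the condition $\psi(V_B)=V_{B'}$ defines a bijection $B\mapsto B'$ between them.
It satisfies $d_B=d_{B'}$ and $\dim(B)=\dim(B')$.
\end{theorem}

\proof
Finiteness follows from Proposition \ref{component}, because $J_n(X)$ is empty for large $n$. Let $B$ be a complete pencil on $X$.
Then $\psi(V_B)$ is a component of some $J_n(X')$. By Lemma \ref{jump}, it has the form $V_{B'}$ for a quotient $B'$ of the Albanese variety of $X'$.
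Clearly $\dim(B')=\dim(B)$, and $d_{B'}=d_B$ by Lemma \ref{cup length}. The isomorphism $V_B\ra V_{B'}$ respects the lines spanned by the homology classes of the images.
So $B'$ is a pencil by Lemma \ref{stabilizer}, and it is complete by Lemma \ref{complete}. The same reasoning applies to $\psi^{-1}$.
\qed

\begin{corollary}
\label{families}
Let $X\ra S$ be a smooth projective morphism with geometrically connected fibers, over a connected scheme $S$. For all $d,q\geq 0$, the number of complete pencils with
$d_B=d$ and $\dim(B)=q$ is the same on all geometric fibers.
\end{corollary}

\proof
Locally on $S$, some prime $\ell$ is invertible. There the cohomology algebras of the geometric fibers are locally isomorphic, by smooth and proper base-change.
So the number in question is locally constant.
\qed

\end{document}
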